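\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={\rm(\arabic*)},ref=\arabic*}
\setlist[enumerate,2]{label={\rm(\roman*)},ref=\roman*}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conventions}{Conventions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Gal}{Gal}
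\DeclareMathOperator{\Hom}{Hom}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fA}{\mathfrak{A}}

\title[Finite subgroups of the plane Cremona group]{Finite subgroups of the plane Cremona group in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to isomorphism, the finite subgroups of $\Bir(\PP^2)$ over an algebraically closed field of any characteristic $p>0$. We classify up to conjugacy those of order divisible by $p$, leaving aside, when $p\leq 5$, the groups that act faithfully on a del Pezzo surface of degree at most six.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

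Throughout, $\kk$ is an algebraically closed field of characteristic $p$, and $C$ is a smooth projective curve over $\kk$. Theorem~\ref{B} holds for every $p\geq 0$; the other main results concern $p>0$. A finite group is \emph{wild} if $p$ divides its order, and \emph{tame} otherwise.

The classification of the finite subgroups of the complex plane Cremona group goes back to Bertini, Kantor and Wiman. Its modern form is due to Dolgachev and Iskovskikh \cite{DI}; see also \cite{Blanc09,Blanc11}. The problem of extending it to positive characteristic is raised in \cite[Section~9]{DI}. Tame actions lift to characteristic zero \cite{Serre10}, so the new groups are wild. Every finite subgroup acts on a del Pezzo surface or on a conic bundle, and the automorphism groups of del Pezzo surfaces are now known in all characteristics, by the work of Dolgachev, Duncan and Martin \cite{DD,DModd,DMeven}.

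Conic bundles are the remaining case, and here only partial results were available. Dolgachev showed that there are no elements of order $p^3$ and studied those of order $p^2$ \cite{Dolgachev}. Chen and Shramov proved the $p$-Jordan property \cite{CS}. Duncan, Heath and Urech showed that the representation dimension of the finite subgroups is unbounded \cite{DHU}. Some results on elementary abelian $p$-subgroups appear in \cite{EA}, and the maximal infinite algebraic subgroups are studied in \cite{SZ}. We determine all finite groups acting on conic bundles, together with all their actions.

Such a group $G$ is an extension of a group $H$ acting on the base $C$ by a group $N$ acting on the fibres. When $N$ is trivial, Blanc \cite[Proposition~5.2.2]{Blanc09} and Fong \cite[Section~3.3]{Fong} determine the action by Galois cohomology, using Tsen's theorem for $\kk(C)^H$. We combine this with a second consequence of Tsen's theorem: any extension of $H$ splits over the absolute Galois group of $\kk(C)^H$. This device is familiar from the theory of fields of moduli \cite{DeDo}. It identifies the actions of $G$ with the embeddings of a twisted form of $N$ in $\PGL_2$ (Proposition~\ref{twist}). We classify these embeddings, starting from the results of Beauville \cite{Beauville} and Faber \cite{Faber} for untwisted groups, and obtain the following list.

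\begin{theoremA}\label{A}
Assume that $p>0$. A finite group $G$ is isomorphic to a subgroup of $\Bir(\PP^2)$ if and only if one of the following holds.
\begin{enumerate}
\item\label{A1} There is a normal subgroup $N\subset G$ such that $G/N$ embeds in $\PGL_2(\kk)$ and one of these conditions is satisfied:
\begin{enumerate}
\item for some $n$ prime to $p$, the group $N$ is cyclic of order $n$, or dihedral of order $2n$ with $n\geq 3$, and each element of $G$ acts on its cyclic subgroup of order $n$ by the identity or by inversion;
\item $N\simeq(\ZZ/2\ZZ)^2$;
\item $N=V\rtimes\mu$, where $V\neq0$ is a vector space over a finite field $\FF$ of characteristic $p$ and $\mu\subset\FF^*$ acts by scalars, and $G$ acts trivially on $N/V$.
\end{enumerate}
\item\label{A2} The group $G$ embeds in one of
\[
\PGL_3(\kk),\qquad \PGL_2(\kk)^2\rtimes\ZZ/2\ZZ,\qquad (\kk^*)^2\rtimes(\fS_3\times\ZZ/2\ZZ),
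\]
the automorphism groups of $\PP^2$, of $\PP^1\times\PP^1$ and of the sextic del Pezzo surface.
\item\label{A3} The group $G$ embeds in the automorphism group of a del Pezzo surface of degree at most five. These finitely many groups are listed in \cite{DD,DModd,DMeven}.
\end{enumerate}
\end{theoremA}

The finite subgroups of $\PGL_2(\kk)$ are recalled in Theorem~\ref{dickson}; for $\PGL_3(\kk)$, see \cite{Bloom,Hartley}. Case~\eqref{A1} places no condition on the class of the extension. For instance, every extension of a finite group $H\subset\PGL_2(\kk)$ by any finite $\FF_p[H]$-module occurs.

To describe the actions, let $J(C)=\PGL_2(\kk(C))\rtimes\Aut(C)$ be the group of birational maps of $C\times\PP^1$ that preserve the projection to $C$. Given a homomorphism $\pi\colon G\to\Aut(C)$, let $\cR(\pi)$ be the set of injective homomorphisms $G\to J(C)$ lifting $\pi$, modulo conjugation by $\PGL_2(\kk(C))$. Exceptional and affine groups are introduced in Definition~\ref{types}.

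\begin{theoremA}\label{B}
Let $G$ be a finite group and $\pi\colon G\to\Aut(C)$ a homomorphism with kernel $N$ and image $H$. Put $L=\kk(C)$ and $K=L^H$, and let $\varphi$ be Euler's function. The set $\cR(\pi)$ is empty unless $N$ is one of the groups below.
\begin{enumerate}
\item\label{B1} If $N$ is trivial, then $\cR(\pi)$ has one element.
\item\label{B2} If $N\simeq\ZZ/2\ZZ$ and $p\neq2$, then $\cR(\pi)\simeq K^*/K^{*2}$.
\item\label{B3} If $N$ is tame and cyclic of order $n\geq3$, then $\cR(\pi)\neq\emptyset$ if and only if $G$ acts on $N$ through $\{\pm1\}$. In that case it has $\varphi(n)/2$ elements.
\item\label{B4} If $N$ is dihedral of order $2n$, with $n\geq 3$ and $p\nmid n$, then $\cR(\pi)\neq\emptyset$ if and only if $G$ acts on the rotations through $\{\pm1\}$. In that case it consists of $\varphi(n)/2$ copies of $K^*/K^{*2}$.
\item\label{B5} If $N\simeq(\ZZ/2\ZZ)^2$ and $p\neq2$, then $\cR(\pi)\simeq H^1(K,N)$, where the Galois group acts on $N$ through $H$.
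\item\label{B6} If $N$ is exceptional, then $\cR(\pi)$ is the set of conjugacy classes of homomorphisms $G\to\PGL_2(\kk)$ that are injective on $N$.
\item\label{B7} If $N=V\rtimes\mu$ is affine, with field $\FF$ and $r=\dim_\FF V$, then $\cR(\pi)\neq\emptyset$ if and only if $G$ acts trivially on $N/V$. In that case the classes for which $N$ fixes a point of $\PP^1(L)$ form $[\FF:\FF_p]$ families. Each family is the complement of finitely many proper linear subspaces in $\PP^{r-1}(K)$, as described in Proposition~\ref{affine}.

Further classes exist exactly when $p=2$ and $N=V$. They correspond to the injective $H$-equivariant homomorphisms $N\to L^*/L^{*2}$.
\end{enumerate}
\end{theoremA}

If $C$ has positive genus, then $J(C)=\Bir(C\times\PP^1)$, so Theorem~\ref{B} classifies the finite subgroups of this group in every characteristic. For $C=\PP^1$ we get the de Jonqui\`eres group $J=J(\PP^1)\subset\Bir(\PP^2)$, and one must also decide when two embeddings in $J$ become conjugate in $\Bir(\PP^2)$. We call \emph{product} an embedding $(\psi_1,\psi_2)\colon G\to\PGL_2(\kk)^2\subset J$, where $\psi_1$ gives the action on the base.

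\begin{theoremA}\label{C}
Let $G$ be a wild finite group. If $p\leq5$, assume that $G$ has no faithful action on a del Pezzo surface of degree at most six. Up to conjugacy, each embedding $G\to\Bir(\PP^2)$ belongs to exactly one of the following families.
\begin{enumerate}
\item\label{C1} Embeddings in $\Aut(\PP^2)$ without a fixed point. Two of them are conjugate in $\Bir(\PP^2)$ if and only if they are conjugate in $\Aut(\PP^2)$.
\item\label{C2} Embeddings in $\Aut(\PP^1\times\PP^1)$ that exchange the rulings and have no fixed point. Two of them are conjugate if and only if they are conjugate in $\Aut(\PP^1\times\PP^1)$.
\item\label{C3} Embeddings in $J$ that are not conjugate in $J$ to a product. Two of them are conjugate if and only if they are conjugate in $J$.
\item\label{C4} Products. If $G$ embeds in $\PGL_2(\kk)$, they are all conjugate. Otherwise, two products are conjugate if and only if they are conjugate in $J$ after a suitable ordering of the two factors of each.
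\end{enumerate}
\end{theoremA}

For $p\geq7$, Theorems~\ref{B} and~\ref{C} cover all wild subgroups. The wild groups left aside for $p\leq5$ have Sylow $p$-subgroups of bounded order (Remark~\ref{starremark}). For these groups, and for tame groups, we determine conjugacy only within $J$. Here is the outcome for cyclic groups.

\begin{corollaryA}\label{D}
Assume that $p\geq7$. An element of $\Bir(\PP^2)$ of finite order divisible by $p$ is conjugate to an element of exactly one of the following kinds:
\begin{enumerate}
\item\label{D1} $(x,y)\mapsto(x+1,\zeta y)$, where $\zeta$ is a root of unity, unique up to inversion;
\item\label{D2} $(x,y)\mapsto(x+1,f(x^p-x)/y)$, where $f$ is a non-constant monic square-free polynomial, unique up to translation of its variable;
\item\label{D3} the translation by $1$ on the plane of Witt vectors of length two.
\end{enumerate}
In particular, all elements of order $p^2$ are conjugate.
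\end{corollaryA}

\begin{conventions}
Surfaces are smooth and projective. In $\PGL_2$, we write $\Ga$, $\Gm$ and $\Aff$ for the groups of maps $z\mapsto z+\beta$, $z\mapsto\alpha z$ and $z\mapsto\alpha z+\beta$. We identify $\Aut(C)$ with $\Aut(\kk(C)/\kk)$ by $h\mapsto(h^{-1})^*$.
\end{conventions}

\section{Preliminaries}

\subsection{Minimal models and invariant pencils}

Let $G\subset\Bir(\PP^2)$ be finite. A \emph{model} of $G$ is a surface $X$ with a regular $G$-action and an equivariant birational map to $\PP^2$. A \emph{fibration of rank $r$} is a model $X$ with an equivariant morphism with connected fibres onto a point or a smooth curve $B$, such that $-K_X$ is relatively ample and the relative invariant Picard rank is $r$. We use two standard facts, valid in every characteristic; see \cite{Isk79,Isk96} and \cite[Section~7]{SZ}.
\begin{itemize}
\item Fibrations of rank one exist. If $B$ is a point, $X$ is a del Pezzo surface. Otherwise $X$ is a conic bundle over $B\simeq\PP^1$, and its generic fibre is a projective line.
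\item The two extremal contractions of a fibration of rank two yield two fibrations of rank one, which are said to be joined by a \emph{link}. The graph whose vertices are the isomorphism classes of fibrations of rank one, and whose edges are the links, is connected.
\end{itemize}
Isomorphisms of models are required to commute with the maps to $\PP^2$.

\begin{definition}
A \emph{$G$-pencil} is a $G$-stable subfield $\kk(x)\subset\kk(\PP^2)$ such that $\kk(\PP^2)=\kk(x,y)$ for some $y$. Two $G$-pencils are \emph{adjacent} if together they generate $\kk(\PP^2)$.
\end{definition}

A $G$-pencil conjugates $G$ into $J$, and two adjacent ones conjugate it to a product. By equivariant resolution and contractions over the base, every $G$-pencil comes from a fibration of rank one. We consider the following condition on the abstract group $G$:
\begin{equation}\label{star}
\text{$G$ has no faithful action on a del Pezzo surface of degree $\leq6$.}\tag{$*$}
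\end{equation}

\begin{remark}\label{starremark}
A $p$-subgroup of $(\kk^*)^2\rtimes(\fS_3\times\ZZ/2\ZZ)$ has order dividing $12$. The automorphism group of a del Pezzo surface of degree at most five embeds in the Weyl group $W(E_8)$, of order $2^{14}\cdot3^5\cdot5^2\cdot7$, and it is tame when $p=7$; see \cite{DModd}. So every wild group satisfies \eqref{star} if $p\geq7$. For any $p$, the condition holds when the order of a Sylow $p$-subgroup does not divide $|W(E_8)|$.
\end{remark}

\begin{lemma}\label{pencils}
Let $G\subset\Bir(\PP^2)$ be a finite group satisfying \eqref{star}. Exactly one of the following holds.
\begin{enumerate}
\item There is a model $\PP^2$ on which $G$ has no fixed point. This model is unique.
\item There is a model $\PP^1\times\PP^1$ on which $G$ exchanges the rulings and has no fixed point. This model is unique.
\item There is a $G$-pencil. Any two $G$-pencils are joined by a finite sequence of $G$-pencils in which consecutive terms are adjacent.
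\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{star}, a vertex of the graph of links is a conic bundle, a plane, or a quadric $\PP^1\times\PP^1$ whose rulings are exchanged. A fibration of rank two over a curve joins two conic bundles with the same pencil. A fibration of rank two over a point is a del Pezzo surface of degree seven or eight, which leaves three possibilities:
\begin{itemize}
\item $\PP^1\times\PP^1$ with both rulings invariant, joining two conic bundles with adjacent pencils;
\item the blowup of a plane at a fixed point, joining the plane to the pencil of lines through that point;
\item the blowup of a quadric vertex at a fixed point, joining the quadric to a plane.
\end{itemize}

A quadric vertex has at most one fixed point. Indeed, two distinct fixed points cannot lie on a common fibre, because the rulings are exchanged. Their blowup would therefore be a del Pezzo surface of degree six. Hence a quadric vertex has at most one neighbour, and it has none if there is no fixed point. The neighbours of a plane without fixed points are all quadrics with a fixed point. As the graph is connected, in each of the first two cases the model is unique and the other cases are excluded.

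If neither of the first two cases holds, the links above lead to a conic bundle. A shortest path between two conic bundles contains no quadric vertex. When it passes through a plane, it goes from the pencil of lines through a fixed point to the pencil of lines through another one, and these are adjacent. This proves the last assertion.
\end{proof}

\subsection{Finite subgroups of $\PGL_2$}

\begin{definition}\label{types}
A finite group is \emph{exceptional} if it is isomorphic to $\fA_5$, to $\fA_4$ or $\fS_4$ with $p\neq2$, or to $\PSL_2(\FF_q)$ or $\PGL_2(\FF_q)$ with $q\geq4$ a power of $p$.

A finite group $N$ is \emph{affine} if $N\simeq V\rtimes\mu$, where $V\neq0$ is a vector space over a finite field $\FF$ of characteristic $p$, and $\mu\subset\FF^*$ is a subgroup that acts by scalars and generates the ring $\FF$.
\end{definition}

In an affine group, $V$ is the Sylow $p$-subgroup and $\FF$ is the subring of $\operatorname{End}(V)$ generated by $N$, so both are intrinsic. We write $\bar n\in\FF^*$ for the action of $n\in N$ on $V$. Given an embedding $j\colon\FF\to\kk$ and a field $F\supset\kk$, let $\Hom_j(V,F)$ be the space of additive maps $\lambda$ with $\lambda(\alpha v)=j(\alpha)\lambda(v)$ for all $\alpha\in\FF$. Then
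\begin{equation}\label{eigen}
\Hom_{\FF_p}(V,F)=\bigoplus_j\Hom_j(V,F)
\end{equation}
is the decomposition into eigenspaces for the distinct characters $n\mapsto j(\bar n)$.

The next statement is the classification of Klein and Dickson, in the form given by Faber for separably closed fields.

\begin{theorem}[{\cite[Theorems B and C]{Faber}}]\label{dickson}
Let $\Omega\supset\kk$ be a separably closed field. A non-trivial finite subgroup $N\subset\PGL_2(\Omega)$ is of exactly one of the following types.
\begin{enumerate}
\item It is tame and cyclic. It is then conjugate to a subgroup of $\Gm$.
\item It is dihedral of order $2n$, with $n\geq3$ and $p\nmid n$.
\item It is exceptional, or it is $(\ZZ/2\ZZ)^2$ and $p\neq2$. Each such group occurs, and it gives a single conjugacy class, which has a member in $\PGL_2(\kk)$.
\item It is affine. It then fixes a unique point of $\PP^1(\overline\Omega)$. This point lies in $\PP^1(\Omega)$, except possibly when $p=2$ and $N$ is elementary abelian.
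\end{enumerate}
\end{theorem}

\subsection{Reduction to twisted embeddings}\label{setup}

Let $G,\pi,N,H,L,K$ be as in Theorem~\ref{B}. Let $\Omega$ be a separable closure of $L$, and put $\Gamma=\Gal(\Omega/K)$ and $\Gamma_L=\Gal(\Omega/L)$, so that $\Gamma/\Gamma_L=H$. By Tsen's theorem, $K$ and $L$ are $C_1$-fields. This has two consequences \cite[I.5.9 and II.3]{Serre}:
\begin{itemize}
\item the sets $H^1(\Gamma,\PGL_2(\Omega))$ and $H^1(\Gamma_L,\PGL_2(\Omega))$ are trivial;
\item the group $\Gamma$ is projective: a continuous homomorphism from $\Gamma$ to a finite group lifts along any surjection of finite groups.
\end{itemize}
We also use Galois descent. If $M$ is a finite-dimensional $\Omega$-vector space with a continuous semilinear $\Gamma$-action, then $M^\Gamma\otimes_K\Omega=M$. In particular, taking invariants of such spaces is exact.

Choose a continuous lift $s\colon\Gamma\to G$ of $\Gamma\to H$. Then $G=N\cdot s(\Gamma)$, and $\Gamma$ acts on $N$ by ${}^\gamma n=s(\gamma)\,n\,s(\gamma)^{-1}$. An embedding $\rho\colon N\to\PGL_2(\Omega)$ is \emph{equivariant} if $\rho({}^\gamma n)=\gamma(\rho(n))$ for all $\gamma$ and $n$.

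The fibre product $E=G\times_H\Gamma$ acts on $\Omega$ through $\Gamma$. It contains $N$ and $\Gamma_L$ as normal subgroups, and
\[
E/\Gamma_L=G,\qquad E=N\rtimes\Gamma_s,\quad\text{where }\Gamma_s=\{(s(\gamma),\gamma)\mid\gamma\in\Gamma\}.
\]
A \emph{cocycle} is a locally constant map $a\colon E\to\PGL_2(\Omega)$ with $a_{ee'}=a_e\,e(a_{e'})$. Its restriction to $N$ is a homomorphism.

\begin{proposition}\label{twist}
The following sets are in bijection:
\begin{enumerate}
\item\label{t1} the set $\cR(\pi)$;
\item\label{t2} the classes in $H^1(E,\PGL_2(\Omega))$ that are injective on $N$;
\item\label{t3} the equivariant embeddings $N\to\PGL_2(\Omega)$, modulo conjugation by $\PGL_2(K)$.
\end{enumerate}
The bijections preserve the $\PGL_2(\Omega)$-conjugacy class of the restriction to $N$.
\end{proposition}

\begin{proof}
A lift of $\pi$ has the form $g\mapsto(a_g,\pi(g))$, where $a$ is a cocycle of $G$ with values in $\PGL_2(L)$. It is injective if and only if $a$ is injective on $N$. Conjugation by $c\in\PGL_2(L)$ replaces $a_g$ by $c\,a_g\,g(c)^{-1}$. So inflation maps \eqref{t1} to \eqref{t2}.

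Every class in \eqref{t2} contains a cocycle $a$ that is trivial on $\Gamma_L$. For $\delta\in\Gamma_L$ we then have $a_{e\delta}=a_e$ and $a_{\delta e}=\delta(a_e)$. As $\Gamma_L$ is normal, $a$ factors through $G$ and takes its values in $\PGL_2(L)$. If two such cocycles are related by $c\in\PGL_2(\Omega)$, restriction to $\Gamma_L$ shows that $c\in\PGL_2(L)$. Thus inflation is bijective.

In the same way, every class contains a cocycle that is trivial on $\Gamma_s$, and it is unique up to $\PGL_2(K)$. Such a cocycle has the form $a_{ne}=\rho(n)$, for $n\in N$ and $e\in\Gamma_s$. This formula defines a cocycle exactly when $\rho$ is an equivariant homomorphism. This identifies \eqref{t2} with \eqref{t3}.
\end{proof}

\section{Finite groups acting on conic bundles}

In Sections~\ref{s31}--\ref{s33} we keep the notation of Section~\ref{setup}. Note that $\Gamma$ fixes all roots of unity, since they lie in $\kk$.

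\subsection{Cyclic and dihedral kernels}\label{s31}

\begin{proposition}\label{cyclic}
Assume that $N$ is tame and cyclic of order $m\geq2$. If $m=2$, then $\cR(\pi)\simeq K^*/K^{*2}$. If $m\geq3$, then $\cR(\pi)$ is empty unless $G$ acts on $N$ through $\{\pm1\}$. In that case its elements correspond to the pairs $\{\chi,\chi^{-1}\}$ of faithful characters $N\to\kk^*$.
\end{proposition}

\begin{proof}
Let $\chi$ be a faithful character and let $x\neq x'$ be points of $\PP^1(\Omega)$. Denote by $\rho_{\chi,x,x'}$ the embedding given by $z\mapsto\chi(n)z$ in a coordinate in which $x=0$ and $x'=\infty$. Every embedding has this form, and the only repetition is $\rho_{\chi,x,x'}=\rho_{\chi^{-1},x',x}$. Since $\gamma\circ\rho_{\chi,x,x'}=\rho_{\chi,\gamma x,\gamma x'}$, the embedding is equivariant if and only if $\Gamma$ preserves $\{x,x'\}$ and
\[
{}^\gamma n=n^{\varepsilon(\gamma)}\qquad(\gamma\in\Gamma,\ n\in N),
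\]
where $\varepsilon\colon\Gamma\to\{\pm1\}$ describes the action on $\{x,x'\}$.

For each continuous character $\varepsilon$, the ordered pairs $(x,x')$ with this Galois action form one orbit of $\PGL_2(K)$. This is clear if $\varepsilon$ is trivial. Otherwise $\varepsilon$ defines a separable quadratic extension $K'$, the pair is determined by $x\in K'\setminus K$, and $\Aff(K)$ is transitive on $K'\setminus K$.

If $m=2$, then $p\neq2$, the character $\chi$ is unique, and $\varepsilon$ is an arbitrary element of $\Hom(\Gamma,\{\pm1\})=K^*/K^{*2}$. If $m\geq3$, there is at most one possible $\varepsilon$. It exists if and only if $G=N\cdot s(\Gamma)$ acts on $N$ through $\{\pm1\}$, and the only remaining invariant is $\{\chi,\chi^{-1}\}$.
\end{proof}

\begin{proposition}\label{dihedral}
Assume that $N$ is dihedral, with tame rotation subgroup $R$ of order at least three. Then $\cR(\pi)$ is empty unless $G$ acts on $R$ through $\{\pm1\}$. In that case it consists of one copy of $K^*/K^{*2}$ for each pair $\{\chi,\chi^{-1}\}$ of faithful characters of $R$.
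\end{proposition}

\begin{proof}
The subgroup $R$ is characteristic in $N$. If there is an equivariant embedding, the previous proof shows that $\Gamma$ acts on $R$ through $\{\pm1\}$. Hence so does $G$.

Assume this condition. The centralizer of $R$ in $G$ then maps onto $H$, so we may choose $s$ with values in it. Fix a reflection $w\in N$ and write ${}^\gamma w=r_\gamma w$. The map $\gamma\mapsto r_\gamma$ is a continuous homomorphism to $R$. Choose one character $\chi$ in each pair. By the previous proof, an equivariant embedding is conjugate under $\PGL_2(K)$ to one with
\[
\rho(r)\colon z\mapsto\chi(r)z\quad(r\in R),\qquad \rho(w)\colon z\mapsto\tau/z,
\]
for a unique chosen $\chi$ and some $\tau\in\Omega^*$. The only conjugations preserving this form are $z\mapsto cz$ with $c\in K^*$, and they multiply $\tau$ by $c^2$. Every $\tau$ defines an embedding, which is equivariant if and only if $\gamma(\tau)=\chi(r_\gamma)\tau$ for all $\gamma$. By Hilbert's Theorem~90, the solutions form one coset of $K^*$.
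\end{proof}

\subsection{Four-groups and exceptional kernels}

\begin{proposition}\label{four}
If $N\simeq(\ZZ/2\ZZ)^2$ and $p\neq2$, then $\cR(\pi)\simeq H^1(\Gamma,N)$.
\end{proposition}

\begin{proof}
Identify $N$ with the group of maps $z\mapsto\pm z^{\pm1}$. It is its own centralizer in $\PGL_2(\Omega)$, and its normalizer is the octahedral group $S=N\rtimes\Aut(N)\subset\PGL_2(\kk)$. By Theorem~\ref{dickson}, all embeddings of $N$ are conjugate. So each class in Proposition~\ref{twist}\eqref{t2} contains a cocycle $a$ that is the identity on $N$, and $a$ is unique up to conjugation by $N$.

The cocycle relation gives $a_e\,n\,a_e^{-1}=ene^{-1}$ for $n\in N$. Hence $a$ takes values in $S$, and is therefore a homomorphism $N\rtimes\Gamma_s\to S$ extending the identity of $N$. Such a homomorphism is determined by its restriction to $\Gamma_s$. The component of this restriction in $\Aut(N)$ is the given action of $\Gamma$, and its component in $N$ is an arbitrary element of $Z^1(\Gamma,N)$. Conjugation by $N$ changes the latter by the coboundaries.
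\end{proof}

\begin{proposition}\label{exceptional}
If $N$ is exceptional, then $\psi\mapsto(\pi,\psi)$ induces a bijection onto $\cR(\pi)$ from the set of conjugacy classes of homomorphisms $\psi\colon G\to\PGL_2(\kk)$ that are injective on $N$.
\end{proposition}

\begin{proof}
An exceptional subgroup of $\PGL_2$ has no orbit of length at most two on the line, so its centralizer is trivial. Consequently, if $c\in\PGL_2(L)$ conjugates one embedding $N\to\PGL_2(\kk)$ to another, then the rational map $c\colon C\dashrightarrow\PGL_2$ is constant. This proves injectivity.

Let $g\mapsto(a_g,\pi(g))$ be an injective lift. By Theorem~\ref{dickson}, some element of $\PGL_2(\Omega)$ conjugates $a|_N$ to an embedding $\rho\colon N\to\PGL_2(\kk)$. Given $\rho$, this element is unique, so it is fixed by $\Gamma_L$. We may thus assume that $a|_N=\rho$. Then $a_g$ conjugates $\rho$ to $n\mapsto\rho(gng^{-1})$, so it is constant. Hence $a$ is a homomorphism to $\PGL_2(\kk)$.
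\end{proof}

\subsection{Affine kernels}\label{s33}

Let $N=V\rtimes\mu$ be affine, with field $\FF$, and put $r=\dim_\FF V$. We call a class in $\cR(\pi)$ \emph{split} if the fixed point of $N$ lies in $\PP^1(\Omega)$. Since this point is unique, it then lies in $\PP^1(L)$.

If $G$ acts trivially on $N/V$, then it acts $\FF$-linearly on $V$. For each embedding $j\colon\FF\to\kk$, we then put
\[
W_j=\{\lambda\in\Hom_j(V,\Omega)\mid\lambda({}^\gamma v)=\gamma(\lambda(v))\text{ for all }\gamma\in\Gamma,\ v\in V\}.
\]
By Galois descent, $W_j$ is a $K$-vector space of dimension $r$ that spans $\Hom_j(V,\Omega)$. So for each $v\neq0$, the equation $\lambda(v)=0$ defines a proper subspace of $W_j$. As $K$ is infinite, the set $W_j^\circ$ of injective elements of $W_j$ is not empty.

\begin{proposition}\label{affine}
Split classes exist if and only if $G$ acts trivially on $N/V$. They are then parametrized by the disjoint union of the sets $W_j^\circ/K^*$. Two split classes are equal if and only if their restrictions to $N$ are conjugate in $\PGL_2(\Omega)$.
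\end{proposition}

\begin{proof}
Let $\rho$ be an equivariant embedding with a fixed point in $\PP^1(\Omega)$. This point is fixed by $\Gamma$, so we move it to $\infty$ by an element of $\PGL_2(K)$. The remaining conjugations are those by $\Aff(K)$. Write
\[
\rho(n)\colon z\mapsto\chi(n)z+b(n).
\]
The map $\lambda=b|_V$ is additive and injective, and $\lambda(\bar nv)=\chi(n)\lambda(v)$. By \eqref{eigen}, there is a unique $j$ with $\chi(n)=j(\bar n)$ and $\lambda\in\Hom_j(V,\Omega)$. In particular, $\ker\chi=V$. Equivariance gives $\chi({}^\gamma n)=\chi(n)$, so $G$ acts trivially on $N/V$.

Now assume this condition, fix $j$, and put $\chi(n)=j(\bar n)$. The formula for $\rho$ defines a homomorphism exactly when $b$ belongs to $Z^1=Z^1(N,\Omega)$, where $N$ acts on $\Omega$ by $\chi$. This homomorphism is injective exactly when $b|_V$ is. The order of $N/V$ is invertible in $\Omega$, so restriction identifies $H^1(N,\Omega)$ with $H^1(V,\Omega)^{N/V}=\Hom_j(V,\Omega)$. We obtain an exact sequence
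\[
\Omega\xrightarrow{\ c\,\mapsto\,(1-\chi)c\ }Z^1\longrightarrow\Hom_j(V,\Omega)\longrightarrow0.
\]
It is compatible with the semilinear action of $\Gamma$ given by $(\gamma b)({}^\gamma n)=\gamma(b(n))$, and $\rho$ is equivariant exactly when $b$ is invariant. Taking invariants gives an exact sequence
\[
K\longrightarrow(Z^1)^\Gamma\longrightarrow W_j\longrightarrow0.
\]
Conjugation by the translations over $K$ changes $b$ by the image of the first map. Conjugation by $z\mapsto cz$ multiplies $b$ by $c$. This yields the parametrization.

Finally, suppose that two embeddings of this form are conjugate in $\PGL_2(\Omega)$. The conjugating element fixes $\infty$, so they have the same $j$, and $\lambda'=c\lambda$ for some $c\in\Omega^*$. As $\lambda$ and $\lambda'$ are invariant, $c\in K^*$.
\end{proof}

By Theorem~\ref{dickson}, non-split classes can occur only if $p=2$ and $N=V$.

\begin{proposition}\label{wound}
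Assume that $p=2$ and $N=V$. The non-split classes correspond, through the determinant, to the injective $H$-equivariant homomorphisms $N\to L^*/L^{*2}$. Such homomorphisms always exist.
\end{proposition}

\begin{proof}
Let $\rho$ be an equivariant embedding whose fixed point $x$ does not lie in $\PP^1(\Omega)$. An involution has trace zero, so its fixed point equation shows that $t=x^2$ lies in $\Omega$. By equivariance, $t\in K\setminus K^2$. Since $[K:K^2]=2$, we have $K^{1/2}=K+Kx$. So all possible points $x$ are equivalent under $\Aff(K)$, and we fix one of them.

Its stabilizer $U\subset\PGL_2(\Omega)$ consists of the classes of the non-zero matrices $\left[\begin{smallmatrix}a&ct\\c&a\end{smallmatrix}\right]$, of determinant $a^2+c^2t$. Since $\Omega=\Omega^2\oplus\Omega^2t$, the determinant is a $\Gamma$-equivariant isomorphism $U\to\Omega^*/\Omega^{*2}$. In particular, $U$ is abelian, so the remaining conjugations act trivially. The non-split classes thus correspond to the equivariant injections $N\to\Omega^*/\Omega^{*2}$. The group $\Gamma_L$ acts trivially on $N$, because $N$ is abelian. Squaring is injective on $\Omega^*$, so Hilbert's Theorem~90 gives $(\Omega^*/\Omega^{*2})^{\Gamma_L}=L^*/L^{*2}$. This proves the first claim.

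Choose points $x_1,\dots,x_m\in C$ in distinct free $H$-orbits. Choose $f_i\in L^*$ with valuation $1$ at $x_i$ and $0$ at all other points of these orbits. The $f_i$ generate a free $\FF_2[H]$-submodule of rank $m$ in $L^*/L^{*2}$. Every finite $\FF_2[H]$-module embeds in a free one, which proves the second claim.
\end{proof}

\begin{example}
When $N=V$, the split actions have explicit equations. Here $\FF=\FF_p$, and $W_j^\circ$ is the set of $H$-equivariant additive injections $\lambda\colon V\to L$. Choose $\theta\in L$ of trace $1$ over $K$ and a set-theoretic section $\sigma\colon H\to G$. Put
\[
b_g=\sum_{h\in H}\lambda\bigl(g\,\sigma(h)\,\sigma(\pi(g)h)^{-1}\bigr)\cdot(\pi(g)h)(\theta).
\]
Then $b_{gg'}=b_g+\pi(g)(b_{g'})$ and $b|_V=\lambda$. So $g\mapsto(z\mapsto z+b_g,\ \pi(g))$ is an injective lift of $\pi$ with invariant $\lambda$.
\end{example}

\subsection{Products}

We now take $C=\PP^1$. Two products $(\psi,\psi')$ and $(\psi,\psi'')$ are \emph{equivalent over $\psi$} if they define the same element of $\cR(\psi)$.

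\begin{definition}
Let $\psi$ and $\psi'$ be the two factors of a product, in either order. A \emph{move} replaces $\psi'$ by a homomorphism $\psi''$ that is not conjugate to $\psi'$ in $\PGL_2(\kk)$, and such that $(\psi,\psi')$ and $(\psi,\psi'')$ are equivalent over $\psi$. If there is such a move, the factor $\psi'$ is \emph{movable}.
\end{definition}

\begin{lemma}\label{move}
Consider a move as above, and assume that $N=\ker\psi$ is non-trivial. After conjugating $\psi'$ and $\psi''$ in $\PGL_2(\kk)$, they agree on $N$, and $\psi'(N)$ is contained in $\Gm$ or in $\Ga$.
\end{lemma}

\begin{proof}
There is a rational map $c\colon\PP^1\dashrightarrow\PGL_2$ with $\psi''(g)=c\,\psi'(g)\,g(c)^{-1}$ for all $g\in G$. It is not constant, since $\psi'$ and $\psi''$ are not conjugate. After conjugating $\psi''$, we may assume that $c$ takes the value $1$ at some point. For $n\in N$ we have $\psi''(n)=c\,\psi'(n)\,c^{-1}$. So $\psi''=\psi'$ on $N$, and all values of $c$ centralize $\psi'(N)$. This centralizer has positive dimension, hence contains a conjugate of $\Gm$ or of $\Ga$. Each of these two groups is its own centralizer in $\PGL_2(\kk)$.
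\end{proof}

\begin{proposition}\label{onemove}
Let $G$ be a wild group that satisfies \eqref{star} and does not embed in $\PGL_2(\kk)$. At most one factor of a product $(\psi_1,\psi_2)$ is movable.
\end{proposition}

\begin{proof}
Put $N_i=\ker\psi_i$ and $H_i=\psi_i(G)$. Both $N_i$ are non-trivial, and $N_1\cap N_2=\{1\}$. Suppose that both factors are movable, to $\psi_1'$ and $\psi_2'$ respectively, normalized as in Lemma~\ref{move}. Each of $\psi_1(N_2)$ and $\psi_2(N_1)$ is a non-trivial subgroup of $\Gm$ or $\Ga$. Its normalizer is contained in $\Gm\rtimes\ZZ/2\ZZ$ in the first case, and in $\Aff(\kk)$ in the second.

Assume that both lie in $\Gm$. Then $G$ embeds in a product of two dihedral groups of order $2n$, with $p\nmid n$. As $G$ is wild, $p=2$ and $n$ is odd. For a primitive $n$-th root of unity $\zeta$, the four maps sending $(x,y)$ to
\[
(\zeta x,\zeta y),\quad(1/y,1/x),\quad(\zeta x,\zeta^{-1}y),\quad(y,x)
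\]
generate such a product. They act regularly on the sextic del Pezzo surface, which contradicts \eqref{star}.

So we may assume that $\psi_1(N_2)\subset\Ga$. Then $\psi_1$ and $\psi_1'$ take values in $\Aff(\kk)$. They have the same linear part $\chi_1$, because it is determined by the conjugation action on $\psi_1(N_2)$. Let $b_1$ and $b_1'$ be their constant terms. The formula
\[
\theta(g)\colon z\mapsto\chi_1(g)z+b_1'(g)-b_1(g)
\]
defines a homomorphism that is trivial on $N_2$, and so factors through $H_2$. It has no fixed point in $\kk$, since otherwise a translation would conjugate $\psi_1$ to $\psi_1'$. Hence $\theta(G)$ and $H_2$ are wild. Two cases remain.

\emph{Case 1: $\psi_2(N_1)\subset\Ga$.} Write $\psi_2(g)\colon z\mapsto\chi_2(g)z+b_2(g)$. The group $H_2$ is affine, with translation subgroup $V_2$. The homomorphism $\theta$ induces a non-zero additive map $u\colon V_2\to\kk$ with $u(\chi_2(g)v)=\chi_1(g)u(v)$. By \eqref{eigen}, $\chi_1=\chi_2^q$ for some power $q$ of $p$. For each $c\in\kk$, we therefore get a homomorphism $G\to\Aff(\kk)$ sending $g$ to
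\[
z\mapsto\chi_1(g)z+b_1(g)+c\,b_2(g)^q.
\]
If $g\neq1$ and $\chi_1(g)=1$, then $\chi_2(g)=1$ and $(b_1(g),b_2(g))\neq(0,0)$. So this homomorphism is injective for general $c$, a contradiction.

\emph{Case 2: $\psi_2(N_1)\subset\Gm$.} As $H_2$ is wild, $p=2$ and $H_2$ is dihedral of order $2n$, with $n\geq3$ odd. The character $\chi_1$ has odd order and factors through $H_2$, so it is trivial. Thus $G/N_1=H_1$ is a $2$-group. The centralizer $G_0$ of $N_1$ has index two in $G$, and it is the preimage of $\Gm$ under both $\psi_2$ and $\psi_2'$. The character $\psi_2'/\psi_2$ of $G_0$ factors through the $2$-group $G_0/N_1$, so it is trivial. A chosen element of $G\setminus G_0$ is sent by $\psi_2$ and $\psi_2'$ to maps $z\mapsto\tau/z$ and $z\mapsto\tau'/z$, which are conjugate under $\Gm(\kk)$. Hence $\psi_2$ and $\psi_2'$ are conjugate, a contradiction.
\end{proof}

\begin{proposition}\label{allconjugate}
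Let $G$ be a wild group that satisfies \eqref{star} and embeds in $\PGL_2(\kk)$. Then all its products are conjugate in $\Bir(\PP^2)$.
\end{proposition}

\begin{proof}
Fix an embedding $\psi_0\colon G\to\PGL_2(\kk)$. If $\psi$ is injective, $\cR(\psi)$ has one element by Proposition~\ref{twist}. So any product $(\psi,\psi')$ is conjugate to $(\psi,\psi_0)$, hence to $(\psi_0,\psi)$, and hence to $(\psi_0,1)$. It remains to conjugate a given product $(\psi_1,\psi_2)$ to one with an injective factor.

Assume that both kernels $N_1$ and $N_2$ are non-trivial. They intersect trivially, while an exceptional group has a unique minimal normal subgroup. So $G$ is not exceptional. Dihedral groups with tame rotation subgroup do not satisfy \eqref{star}. By Theorem~\ref{dickson}, $G=V\rtimes\mu$ is therefore affine.

Every non-trivial normal subgroup of $G$ meets $V$ non-trivially, so neither $\psi_i$ is trivial on $V$. After conjugation, $\psi_i$ takes values in $\Aff(\kk)$. By \eqref{eigen}, its linear part is $g\mapsto j_i(\bar g)$ and its restriction to $V$ is an element $\lambda_i\in\Hom_{j_i}(V,\kk)$, for some $j_i$. In particular, $N_1$ is an $\FF$-subspace of $V$, and $\lambda_2$ is injective on it.

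As $\kk$ has infinite dimension over $j_2(\FF)$, the map $\lambda_2|_{N_1}$ extends to an injective element of $\Hom_{j_2}(V,\kk)$. This gives an embedding $\psi_2'\colon G\to\Aff(\kk)$ that agrees with $\psi_2$ on $N_1$. By the last assertion of Proposition~\ref{affine}, the products $(\psi_1,\psi_2)$ and $(\psi_1,\psi_2')$ are equivalent over $\psi_1$.
\end{proof}

\section{Proofs of the results}

\begin{proof}[Proof of Theorem~\ref{B}]
If $\cR(\pi)$ is not empty, then $N$ embeds in $\PGL_2(\Omega)$, so it appears in the list by Theorem~\ref{dickson}. Case~\eqref{B1} follows from Proposition~\ref{twist}. Cases~\eqref{B2} and~\eqref{B3} are Proposition~\ref{cyclic}. Cases~\eqref{B4}, \eqref{B5} and~\eqref{B6} are Propositions~\ref{dihedral}, \ref{four} and~\ref{exceptional}. Case~\eqref{B7} follows from Propositions~\ref{affine} and~\ref{wound}; in the latter, $N/V$ is trivial.
\end{proof}

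\begin{proof}[Proof of Theorem~\ref{A}]
The groups in \eqref{A2} and \eqref{A3} act faithfully on rational surfaces. In case~\eqref{A1}, choose $\pi\colon G\to\Aut(\PP^1)$ with kernel $N$. In (iii), replace $\FF$ by the subfield generated by $\mu$; for $p=2$, note that (ii) is a special case of (iii). Theorem~\ref{B} shows that $\cR(\pi)$ is not empty, so $G$ embeds in $J$.

Conversely, let $G\subset\Bir(\PP^2)$ be finite, and take a fibration $X\to B$ of rank one. If $B$ is a point, then $X$ is $\PP^2$, $\PP^1\times\PP^1$, or a del Pezzo surface of degree at most six, so \eqref{A2} or \eqref{A3} holds. Otherwise $G$ is conjugate to a subgroup of $J$, and we apply Theorem~\ref{B}. If the kernel is exceptional, $G$ embeds in $\PGL_2(\kk)^2$. In every other case, \eqref{A1} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Remark~\ref{starremark} and our assumption, $G$ satisfies \eqref{star}. Lemma~\ref{pencils} settles \eqref{C1} and \eqref{C2}, and shows that the other embeddings are exactly those conjugate into $J$.

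Consider an embedding in $J$. If it has a $G$-pencil other than the standard one, then by Lemma~\ref{pencils} it has one adjacent to the standard one. It is then conjugate in $J$ to a product. So an embedding in family~\eqref{C3} has a unique $G$-pencil. It cannot be conjugate to a product, which has at least two. A conjugation between two embeddings of this family preserves the standard pencil, so it lies in $J$.

It remains to treat products. By Proposition~\ref{allconjugate}, we may assume that $G$ does not embed in $\PGL_2(\kk)$. The condition in \eqref{C4} is clearly sufficient. Conversely, two conjugate products give two pairs of adjacent $G$-pencils in the same function field. By Lemma~\ref{pencils}, there is a sequence of $G$-pencils $L_0,\dots,L_m$, with consecutive terms adjacent, that begins with the first pair and ends with the second. Let $\psi_i\colon G\to\PGL_2(\kk)$ be the action on $L_i$, defined up to conjugacy. For $0<i<m$, the products $(\psi_i,\psi_{i-1})$ and $(\psi_i,\psi_{i+1})$ are equivalent over $\psi_i$. So, up to ordering and conjugating the factors, the two given products are joined by a sequence of moves.

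If there is no move, we are done. After a move, the new factor is movable, since the move can be reversed. By Proposition~\ref{onemove}, the other factor is not. Hence all the moves keep the same factor $\psi$. Once $\psi$ is placed first, the two products are conjugate in $J$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $g$ be such an element, and put $G=\langle g\rangle$. Every automorphism of $\PP^2$ or $\PP^1\times\PP^1$ has a fixed point, so by Theorem~\ref{C} we may assume that $g\in J$. Each of the cyclic groups $N$ and $H$ is tame or of order $p$. After conjugation, $\pi(g)$ is $x\mapsto\zeta x$ or $x\mapsto x+1$.

If $N$ has order $p$, then $\cR(\pi)$ has one element, by Theorem~\ref{B}\eqref{B7} with $\FF=\FF_p$ and $r=1$. If $H$ is tame, this element is represented by $(\zeta x,y+1)$, which is of kind~\eqref{D1} after exchanging the coordinates. If $H$ has order $p$, we obtain the only class of elements of order $p^2$. The element in \eqref{D3} has order $p^2$, so it represents this class.

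Now let $N$ be tame of order $m$, so that $\pi(g)$ is $x\mapsto x+1$. If $m\neq2$, Theorem~\ref{B}\eqref{B1} and Proposition~\ref{cyclic} show that the classes are represented by the maps $(x+1,\zeta y)$, with $\zeta$ of order $m$ taken up to inversion. For $m\geq3$, the group $G$ does not embed in $\PGL_2(\kk)$. For either ordering of the factors, the pair $\{\zeta,\zeta^{-1}\}$ is an invariant of conjugacy in $J$. By Theorem~\ref{C}\eqref{C4}, it is an invariant of conjugacy in $\Bir(\PP^2)$.

If $m=2$, then $K=\kk(u)$ with $u=x^p-x$, and $K^*/K^{*2}$ is represented by the monic square-free polynomials $f(u)$. Choose $s$ with values in $\langle g^2\rangle$. The map $(x+1,f(u)/y)$ then corresponds to the involution $z\mapsto f/z$, whose fixed points are $\pm\sqrt f$. So it represents the class of $f$. For $f=1$ it is conjugate to $(x+1,-y)$. For $f\neq1$, the determinant $-f(x^p-x)$ of $g^p$ is not a square in $\kk(x)$, so the embedding belongs to family~\eqref{C3} of Theorem~\ref{C}. A conjugation between two such elements therefore lies in $J$. Its action on the base commutes with $x\mapsto x+1$, so it is a translation $x\mapsto x+c$. This translates $u$ by $c^p-c$, which can be any element of $\kk$.
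\end{proof}

\begin{thebibliography}{DHU25}

\bibitem[Bea10]{Beauville} A.~Beauville, \emph{Finite subgroups of $\PGL_2(K)$}, in: Vector bundles and complex geometry, Contemp. Math. \textbf{522}, 2010, 23--29.

\bibitem[Bla09]{Blanc09} J.~Blanc, \emph{Sous-groupes alg\'ebriques du groupe de Cremona}, Transform. Groups \textbf{14} (2009), 249--285.

\bibitem[Bla11]{Blanc11} J.~Blanc, \emph{Elements and cyclic subgroups of finite order of the Cremona group}, Comment. Math. Helv. \textbf{86} (2011), 469--497.

\bibitem[Blo67]{Bloom} D.~M.~Bloom, \emph{The subgroups of $\PSL(3,q)$ for odd $q$}, Trans. Amer. Math. Soc. \textbf{127} (1967), 150--178.

\bibitem[CS21]{CS} Y.~Chen and C.~Shramov, \emph{Automorphisms of surfaces over fields of positive characteristic}, arXiv:2106.15906.

\bibitem[DD97]{DeDo} P.~D\`ebes and J.-C.~Douai, \emph{Algebraic covers: field of moduli versus field of definition}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{30} (1997), 303--338.

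\bibitem[Dol09]{Dolgachev} I.~Dolgachev, \emph{On elements of order $p^s$ in the plane Cremona group over a field of characteristic $p$}, Proc. Steklov Inst. Math. \textbf{264} (2009).

\bibitem[DD19]{DD} I.~Dolgachev and A.~Duncan, \emph{Automorphisms of cubic surfaces in positive characteristic}, Izv. Math. \textbf{83} (2019).

\bibitem[DI09]{DI} I.~Dolgachev and V.~Iskovskikh, \emph{Finite subgroups of the plane Cremona group}, in: Algebra, arithmetic, and geometry, Vol.~I, Progr. Math. \textbf{269}, 2009, 443--548.

\bibitem[DM24]{DModd} I.~Dolgachev and G.~Martin, \emph{Automorphisms of del Pezzo surfaces in odd characteristic}, J. Lond. Math. Soc. (2) \textbf{109} (2024); arXiv:2303.16170.

\bibitem[DM25]{DMeven} I.~Dolgachev and G.~Martin, \emph{Automorphisms of del Pezzo surfaces in characteristic $2$}, Algebra Number Theory \textbf{19} (2025).

\bibitem[DHU25]{DHU} A.~Duncan, B.~Heath and C.~Urech, \emph{Representations of finite subgroups of Cremona groups}, arXiv:2507.04474.

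\bibitem[EA26]{EA} M.~Esna Ashari, \emph{$p$-elementary non-cyclic subgroups of the Cremona group of the plane}, arXiv:2607.09941.

\bibitem[Fab11]{Faber} X.~Faber, \emph{Finite $p$-irregular subgroups of $\PGL_2(k)$}, arXiv:1112.1999.

\bibitem[Fon23]{Fong} P.~Fong, \emph{Algebraic subgroups of the group of birational transformations of ruled surfaces}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023), Article~13.

\bibitem[Har25]{Hartley} R.~W.~Hartley, \emph{Determination of the ternary collineation groups whose coefficients lie in the $GF(2^n)$}, Ann. of Math. (2) \textbf{27} (1925), 140--158.

\bibitem[Isk79]{Isk79} V.~Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 19--43.

\bibitem[Isk96]{Isk96} V.~Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys \textbf{51} (1996), 585--652.

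\bibitem[SZ21]{SZ} J.~Schneider and S.~Zimmermann, \emph{Algebraic subgroups of the plane Cremona group over a perfect field}, \'Epijournal G\'eom. Alg\'ebrique \textbf{5} (2021).

\bibitem[Ser97]{Serre} J.-P.~Serre, \emph{Galois cohomology}, Springer, Berlin, 1997.

\bibitem[Ser10]{Serre10} J.-P.~Serre, \emph{Le groupe de Cremona et ses sous-groupes finis}, S\'eminaire Bourbaki, Exp.~1000, Ast\'erisque \textbf{332} (2010), 75--100.

\end{thebibliography}

\end{document}
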